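\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\XX}{{\mathfrak X}}
\newcommand{\Sp}{{\mathfrak S}_p}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\N}{{\mathrm N}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}

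\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\title{The density of pairs of integer polynomials\\ having prime or squarefree resultant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the resultant of two random monic integer polynomials of degrees $n\ge m\ge 2$ is squarefree with a probability that does not depend on the degrees. We prove the conjectures of Bateman--Horn and of Chowla for the resultant when $n\ge 2(m-1)$ and $n\ge\frac32(m-1)$, respectively.
\end{abstract}

\section{Introduction}

Let $f(x)=x^m+a_1x^{m-1}+\cdots+a_m$ and $g(x)=x^n+b_1x^{n-1}+\cdots+b_n$ be random polynomials with integer coefficients. Their resultant $\Res(f,g)$ is an irreducible polynomial in the $m+n$ coefficients. When it is nonzero, its absolute value is the order of the ring $\Z[x]/(f,g)$. In this paper we ask how often this order is squarefree, and how often it is prime.

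Three standard conjectures about the values of an irreducible polynomial apply here. The values should be squarefree with probability equal to the product of the local densities. They should be prime with the frequency predicted by Bateman and Horn \cite{BH} (see \cite[Appendix A]{DS} for several variables). Finally, following Chowla, the Liouville function $\lambda$ should have mean zero along them.

To state our results, we order monic polynomials by the usual height $H(f)=\max_i|a_i|^{1/i}$, as in \cite{BSW}. Let $\FF(H)$ be the set of pairs $(f,g)$ with $H(f),H(g)\le H$, so that
\[
|\FF(H)|\sim 2^{m+n}H^{m(m+1)/2+n(n+1)/2},
\]
and $\Res(f,g)\ll H^{mn}$ on $\FF(H)$. We set $\lambda(-k)=\lambda(k)$ and $\lambda(0)=0$.

\begin{theorem}\label{thm:main}
Let $2\le m\le n$ be fixed, and let $H\to\infty$.
\begin{itemize}
\item[{\rm (a)}] The proportion of $(f,g)\in\FF(H)$ for which $\Res(f,g)$ is squarefree tends to
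\[
\prod_p\Bigl(1-\frac2{p^2}+\frac1{p^3}\Bigr)=0.4282\ldots.
\]
\item[{\rm (b)}] If $n\ge2(m-1)$, then
\[
\#\{(f,g)\in\FF(H):|\Res(f,g)|\text{ is prime}\}\sim\frac{|\FF(H)|}{mn\log H}.
\]
\item[{\rm (c)}] If $n\ge\frac32(m-1)$, then
\[
\sum_{(f,g)\in\FF(H)}\lambda(\Res(f,g))=o(|\FF(H)|).
\]
\end{itemize}
\end{theorem}

All three parts are unconditional. If $\theta$ is a root of an irreducible $f$, then $\Res(f,g)$ is the norm of $g(\theta)$. At the end of the range in (b), we are therefore counting prime elements in a number field whose norm is only about the square of the discriminant. The same estimates give the following result on ideal classes.

\begin{theorem}\label{thm:classes}
Fix $m\ge2$ and $A>1$. For a number field $K$ of degree $m$, with discriminant $D_K$ and class number $h_K$, put $X=|D_K|^A$. The asymptotic
\[
\#\{\fp\in C: X/2<\N\fp\le X\}\sim\frac{X}{2h_K\log X}\qquad(|D_K|\to\infty)
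\]
holds uniformly in the ideal class $C$ in each of the following cases.
\begin{itemize}
\item[{\rm (a)}] We have $m\ge3$ and $A\ge2$, and $K$ ranges over the fields of squarefree discriminant outside an exceptional set. For any given $\varepsilon>0$, this set may be chosen to have $O(Q^\varepsilon)$ members with $|D_K|\le Q$.
\item[{\rm (b)}] We have $A>2/(1+2\delta)$ for a fixed $\delta\in(0,\frac12]$, and $K$ ranges over the fields whose class group $L$-functions have no zeros with real part greater than $1-\delta$.
\end{itemize}
\end{theorem}

There are $\gg Q^{1/2+1/m}$ fields of degree $m$ with squarefree $|D_K|\le Q$, by \cite{BSW}. So for $m\ge3$, in almost all of them every ideal class contains a prime of norm at most $D_K^2$.

\subsection{Relation to previous work}

Poonen \cite{Poonen} deduced the squarefree conjecture in several variables, for a suitable notion of density, from the $abc$ conjecture. Unconditional cases include binary forms of degree at most six (Greaves \cite{Greaves}) and polynomial discriminants (Bhargava, Shankar and Wang \cite{BSW}).

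For prime values, the circle method applies when the singular locus has large codimension in terms of the degree \cite{DS}. Other known cases rely on special structure. They include $x^2+y^4$ \cite{FI}, $x^3+2y^3$ \cite{HB}, incomplete norm forms of a fixed field \cite{Maynard}, and invariants such as the determinant \cite{KW}. There are also results on average over the polynomial \cite{SS,BST}, in which the argument is much smaller than the coefficients. In Theorem~\ref{thm:main} the degrees are unbounded, there are only $m+n$ variables, and $f$ and $g$ have the same height. We know of no earlier treatment of resultants of general degree.

For the least prime in an ideal class of a field of fixed degree, Thorner and Zaman \cite{TZ} proved the bound $O(|D_K|^{694})$. Ditchen \cite{Ditchen} obtained the exponent $20/3+\varepsilon$ for almost all imaginary quadratic fields with $8\nmid D_K$. Recently, a zero-free half-plane for all Hecke characters of finite order has been announced by Liu \cite{Liu}, following the preprint \cite{OpenAI}, which gives $\Re s>7/8$ over $\Q(\sqrt{-3})$. Any such result can be inserted into Theorem~\ref{thm:classes}(b). For example, $\delta=1/8$ gives the exponent $8/5+\varepsilon$, where estimating each character separately gives $4+\varepsilon$. We make no use of these preprints, and Theorem~\ref{thm:main} requires characters of infinite order as well.

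\subsection{Examples}

If $m=2$ and $g\equiv ux+v\pmod f$, then $\Res(f,g)=v^2-a_1uv+a_2u^2$, and all of Theorem~\ref{thm:main} applies for every $n\ge2$. If $m=3$, then (a) and (c) apply for every $n\ge3$, and (b) for every $n\ge4$. For instance, the number of pairs consisting of a monic cubic and a monic quartic of height at most $H$, with $|\Res(f,g)|$ prime, is asymptotic to $32H^{16}/(3\log H)$.

\subsection{The remaining degrees}

The general conjectures quoted above predict the following.

\begin{conjecture}\label{conj}
Parts {\rm (b)} and {\rm (c)} of Theorem~\ref{thm:main} hold for all $2\le m\le n$.
\end{conjecture}

Outside the stated ranges we prove this only under the Riemann hypothesis for Hecke $L$-functions (Remark~\ref{rem:grh}). The first cases left open are $(m,n)=(3,3)$ for (b) and $(4,4)$ for (c).

\subsection{Methods and organization of the paper}

We divide $g$ by $f$, writing $g=qf+r$. This change of variables has Jacobian $1$, and the resultant depends only on $f$ and $r$, so $q$ can be summed out. The same device is used over $\Z_p$ by Bhargava, Cremona, Fisher and Gajovi\'c \cite[\S3.3]{BCFG}. Part (a) then follows from a lattice point count in the manner of Greaves \cite{Greaves} and Daniel \cite{Daniel}.

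For (b) and (c), we detect the elements $r(\theta)$ using about $|\disc f|^{1/2}$ Hecke characters. Section~\ref{sec:prelim} supplies two facts about these characters. The first is a mean value theorem, valid in every field and proved by two applications of Poisson summation. (For imaginary quadratic fields, compare \cite{DFI}.) It yields an analogue of Titchmarsh's zero-density estimate \cite[\S9.17]{Titchmarsh}. The second is a zero-free strip for almost all fields. Here we adapt the zero detection of Kowalski and Michel \cite{KM}, and the use of induced characters by Lemke Oliver, Thorner and Zaman \cite{LOTZ}.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. The wider range in (c) comes from extracting a small prime factor, as in the work of Matom\"aki and Ter\"av\"ainen \cite{MT}. We prove Theorem~\ref{thm:classes} in Section~\ref{sec:classes}.

\section{Preliminaries}\label{sec:prelim}

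\subsection{Basic notation}

Let $K$ be a number field of degree $m$, and put $K_\infty=K\otimes\R$. We call $K$ an \emph{$S_m$-field} if its Galois closure $\widetilde K$ has group $S_m$. Let $\OO$ be an order of $K$ that is either $\OO_K$ or of the form $\Z[\theta]$. We assume that $\Delta=|\disc\OO|$ is at most $Q$, where $Q$ is large. All estimates are uniform in $K$ and $\OO$.

Write $s=\sigma+it$. Let $\eta>0$ be a small parameter, always chosen last, and put $T=Q^\eta$. The notation $A\lesssim B$ means $A\ll_\eta Q^{C\eta}B$ with $C$ independent of $\eta$.

The letters $\fa,\fb$ denote invertible ideals of $\OO$. A starred sum runs over the integral ideals prime to $\Delta$. These are the same for $\OO$ and $\OO_K$, and $O(k^\varepsilon)$ of them have norm $k$. Let $\kappa$ be the residue at $s=1$ of $\prod_\fm(1-\N\fm^{-s})^{-1}$, where $\fm$ runs over all maximal ideals of $\OO$. The usual bound for the residue of $\zeta_K$ gives $\kappa\ll Q^\varepsilon$.

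Let $\XX$ be the dual of the compact group $\A_K^\times/K^\times\widehat\OO^\times\R_{>0}$. If a unitary Hecke character $\chi$ has archimedean components $(z/|z|)^{k_v}|z|_v^{it_v}$, with $k_v\in\{0,1\}$ at real places, put $\|\chi\|=1+\sum_v(|k_v|+|t_v|)$. For $\chi\in\XX$, the conductor $\ff_\chi$ divides the conductor of $\OO$, whose norm is $[\OO_K:\OO]^2$. Hence
\begin{equation}\label{eq:cond}
|D_K|\,\N\ff_\chi\le Q.
\end{equation}
We write $L(s,\chi)$ for the primitive $L$-function, and $L^*(s,\chi)$ for the same function without its Euler factors at primes dividing $\Delta$. We use the standard analytic theory of these functions \cite[Chapter 5]{IK} freely.

Let $dx$ be the Haar measure on $K_\infty$ for which $\OO$ has covolume $\sqrt\Delta$. For $W\in C_c^\infty(K_\infty^\times)$, put $\widehat W(\chi,s)=\int W(x)\chi(x)|\N x|^{s-1}dx$.

\begin{lemma}\label{lem:poisson}
For $X>0$ and every invertible fractional ideal $\fa$, we have
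\[
\sum_{\alpha\OO=\fa}W(\alpha X^{-1/m})=\frac1{\kappa\sqrt\Delta}\sum_{\chi\in\XX}\frac1{2\pi i}\int_{(2)}\widehat W(\chi,s)\,\chi(\fa)\Bigl(\frac X{\N\fa}\Bigr)^sds.
\]
\end{lemma}

\begin{proof}
Let $\Psi=W(\,\cdot\,X^{-1/m})\otimes1_{\widehat\OO^\times}$. Apply Fourier inversion on the idele class group to $x\mapsto\sum_{\alpha\in K^\times}\Psi(\alpha x)$, and evaluate at the inverse of a finite idele generating $\fa$. When $\widehat\OO^\times$ has volume $1$, the group of idele classes of norm one has volume
$[\widehat\OO_K^\times:\widehat\OO^\times]\,|D_K|^{1/2}\operatorname{res}_{s=1}\zeta_K(s)$.
Comparing the additive measures of the two unit groups at each $p\mid\Delta$ shows that this is $\kappa\sqrt\Delta$.
\end{proof}

\subsection{Mean values and zero density}

A single ideal class can contain far more than $1+N/\sqrt\Delta$ ideals of norm at most $N$, as the principal class shows. The next lemma says that this has little effect in mean square.

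\begin{lemma}\label{lem:mean}
If $N,T_1\ge1$ and $|c_\fa|\le1$, then
\[
\sum_{\chi\in\XX,\ \|\chi\|\le T_1}\Bigl|\,\sumstar_{\N\fa\le N}c_\fa\chi(\fa)\Bigr|^2\ll T_1^m(NQ)^\varepsilon N(N+\sqrt Q).
\]
In particular, there are $O(T_1^mQ^{1/2+\varepsilon})$ characters in the sum.
\end{lemma}

\begin{proof}
We may assume that $c_\fa$ is supported on $N/2<\N\fa\le N$. On the group of elements of norm $\pm1$ in $K_\infty$, choose a smooth function $v$ supported in a fixed compact neighbourhood of $1$, with $0\le v\ll T_1^m$, $\widehat v\ge0$, and $\widehat v(\chi)\ge1$ for $\|\chi\|\le T_1$. A suitable multiple of the convolution square of a symmetric bump function of width $c/T_1$ will do. Take $W$ to be $v$ times a function of the norm, and take $X=\N\fa$. Then Lemma~\ref{lem:poisson} gives
\[
\sum_\chi\widehat v(\chi)\chi(\fa)=\kappa\sqrt\Delta\sum_{\alpha\OO=\fa}v(\alpha|\N\alpha|^{-1/m}).
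\]
Insert the weight $\widehat v(\chi)$ into our sum, expand the square, and apply this identity to $\fa\fb^{-1}$. The sum is then
\[
\ll T_1^m\kappa\sqrt\Delta\sumstar_{\N\fb\le N}\#(\fb^{-1}\cap B),
\]
where $B\subset K_\infty$ is a fixed ball about $0$.

Apply Poisson summation to a nonnegative majorant of $1_B$ whose Fourier transform is supported in $B$. For any lattice $\Lambda\subset K_\infty$ with trace dual $\Lambda^\vee$, this gives
\begin{equation}\label{eq:dual}
\#(\Lambda\cap B)\ll\covol(\Lambda)^{-1}\,\#(\Lambda^\vee\cap B).
\end{equation}
Thus $\#(\fb^{-1}\cap B)\ll N\Delta^{-1/2}\#(\fb\OO^\vee\cap B)$, and it suffices to prove that
\[
\sumstar_{\N\fb\le N}\#(\fb\OO^\vee\cap B)\ll (NQ)^\varepsilon(N+\sqrt\Delta).
\]
The zero vector contributes $O(N^{1+\varepsilon})$. A second use of \eqref{eq:dual} gives
\[
\#(\OO^\vee\cap B)\ll\sqrt\Delta\,\#(\OO\cap B)\ll\sqrt\Delta,
\]
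since only finitely many algebraic integers have bounded degree and bounded conjugates. Finally, if $0\ne\alpha\in\fb\OO^\vee\cap B$, then $\fb$ contains the algebraic integer $\Delta\alpha$, whose norm is $O(\Delta^m)$. So each nonzero $\alpha$ is counted for $O(Q^\varepsilon)$ ideals $\fb$.
\end{proof}

Put $U=\sqrt Q$, and define
\[
M(s,\chi)=\sumstar_{\N\fa\le U}\frac{\mu(\fa)\chi(\fa)}{\N\fa^s},\qquad
R(s,\chi)=1-L^*(s,\chi)M(s,\chi).
\]
For $\sigma>1$ we have $R(s,\chi)=\sum^*_{\N\fa>U}c(\fa)\chi(\fa)\N\fa^{-s}$, where $c(\fa)\ll\N\fa^\varepsilon$ does not depend on $\chi$.

\begin{lemma}\label{lem:second}
For $\frac12\le\sigma\le\frac12+\eta$ and $|t|\le2T$, we have
\[
\sum_{\chi\ne1,\ \|\chi\|\le T}\bigl(|L^*(s,\chi)|^2+|M(s,\chi)|^2\bigr)\lesssim U.
\]
\end{lemma}

\begin{proof}
For $M$, apply Lemma~\ref{lem:mean} in dyadic ranges. For $L^*$, let $S_\chi(x)$ be the sum of $\chi$ over all ideals of $\OO_K$ of norm at most $x$. By \eqref{eq:cond}, the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} has length $N\lesssim U$. Partial summation in it gives
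\[
L^*(s,\chi)\lesssim1+\int_1^N|S_\chi(x)|\,x^{-3/2}dx.
\]
Factor out of each ideal its part $\fd$ supported on the primes dividing $\Delta$. Since $\sum_\fd\N\fd^{-1/2}\ll Q^\varepsilon$, Lemma~\ref{lem:mean} gives $\sum_\chi|S_\chi(x)|^2\lesssim xU$ for $x\le N$. Minkowski's inequality completes the proof.
\end{proof}

\begin{proposition}\label{prop:density}
Let $\frac12\le\sigma\le1$. The total number of zeros $\rho=\beta+i\gamma$ with $\beta\ge\sigma$ and $|\gamma|\le T$ of the functions $L(s,\chi)$, for $\chi\in\XX$ with $\|\chi\|\le T$, is
\[
\lesssim Q^{2(1-\sigma)/(3-2\sigma)}.
\]
\end{proposition}

\begin{proof}
Each function has $\lesssim1$ such zeros, so it suffices to count the $\chi\ne1$ having at least one. We may assume that $\sigma\ge\frac12+\eta$, since there are $\lesssim U$ characters in all. Put $Y=Q^{1/(3-2\sigma)}\ge U$. At a zero we have $R(\rho,\chi)=1$, and so
\[
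\sumstar_{\N\fa>U}\frac{c(\fa)\chi(\fa)}{\N\fa^\rho}e^{-\N\fa/Y}=1+\frac1{2\pi i}\int_{(1/2-\beta)}R(\rho+z,\chi)\Gamma(z)Y^zdz.
\]
Either the sum or the integral is $\gg1$. Applying partial summation in the first case, we find that
\[
1\lesssim\int_U^{YT}\Bigl|\,\sumstar_{\N\fa\le x}c(\fa)\chi(\fa)\Bigr|\frac{dx}{x^{1+\sigma}}
\qquad\text{or}\qquad
1\lesssim Y^{1/2-\sigma}\int_{-2T}^{2T}|R(\tfrac12+it,\chi)|\,dt.
\]
Squaring and using Lemma~\ref{lem:mean}, we see that the first inequality holds for $\lesssim Y^{2-2\sigma}$ characters. By Lemma~\ref{lem:second} and Cauchy--Schwarz, the second holds for $\lesssim UY^{1/2-\sigma}$ characters. Both quantities equal the stated bound.
\end{proof}

\subsection{Zero-free strips for almost all fields}

We regard a Hecke character $\xi$ of a number field $F$ as a character of the Weil group $W_F$, and write $\Ind\xi$ for the induced representation of $W_\Q$; see \cite{Tate}. Fix constants $d$ and $B$. Call $(F,\xi)$ \emph{admissible} if $[F:\Q]\le d$, the character $\xi$ is unitary and not of the form $|\cdot|^{iu}$, and $|D_F|\,\N\ff_\xi\,\|\xi\|\le Q^B$.

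\begin{lemma}\label{lem:linked}
For every $\varepsilon>0$ there is a $\delta\in(0,\frac1{32}]$ such that, for large $Q$, there is a set $\Pi$ of $O(Q^\varepsilon)$ irreducible representations of $W_\Q$ with the following properties.
\begin{itemize}
\item[{\rm (a)}] Each $\pi\in\Pi$ occurs in $\Ind\xi$ for a unitary Hecke character $\xi$ of a field of degree at most $d$.
\item[{\rm (b)}] If $(F,\xi)$ is admissible and $L(s,\xi)$ has a zero with $\sigma\ge1-\delta$ and $|t|\le Q$, then $\Ind\xi$ contains $\pi\otimes|\cdot|^{iu}$ for some $\pi\in\Pi$ and $u\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
After twisting $\xi$ by $|\cdot|^{it}$ and enlarging $B$, we need only consider real zeros. Call an admissible pair \emph{bad} if $L(s,\xi)$ has a real zero $\beta\ge1-\delta$. Call two pairs \emph{linked} if $\Ind\xi$ and some $\Ind\xi'\otimes|\cdot|^{iu}$ have a common constituent. We shall show that a set of pairwise unlinked bad pairs has size $J\ll Q^\varepsilon$. We may then take for $\Pi$ the constituents arising from a maximal such set.

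Let $a_\xi(k)$ be the $k$-th coefficient of $L(s,\xi)$ if $k$ is squarefree, and $0$ otherwise. Then $|a_\xi(p)|\le d$. By Mackey's formula,
\[
L(s,\Ind\xi\otimes\Ind\overline{\xi'})=\prod_EL\bigl(s,(\xi\circ\N_{E/F})(\overline{\xi'}\circ\N_{E/F'})\bigr),
\]
where $E$ runs over the factors of $F\otimes F'$. For unlinked pairs, no character on the right is of the form $|\cdot|^{iu}$, so the product is entire. The series $\sum a_\xi(k)\overline{a_{\xi'}(k)}k^{-s}$ is this product times an Euler product that is holomorphic and $O(Q)$ on $\sigma\ge\frac34$. By convexity, there is a $c=c(d,B)\ge1$ such that this series and $L(s,\xi)$ are both $O(Q^c(1+|t|)^c)$ on $\sigma\ge\frac34$. In particular, for unlinked pairs,
\begin{equation}\label{eq:orth}
\sum_ka_\xi(k)\overline{a_{\xi'}(k)}e^{-k/N}\ll Q^cN^{3/4}.
\end{equation}

Put $V=Q^{8c}$, $Y=(Q^{c+1}V)^8$ and $w_k=\sum_{e\mid k,\,e\le V}\mu(e)$. The series
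\[
\sum_k\frac{w_ka_\xi(k)}{k^s}=\sum_{e\le V}\frac{\mu(e)a_\xi(e)}{e^s}\prod_{p\nmid e}\Bigl(1+\frac{a_\xi(p)}{p^s}\Bigr)
\]
is $L(s,\xi)$ times a function that is holomorphic and $O(V)$ on $\sigma\ge\frac34$. For a bad pair it vanishes at $\beta$. Shifting a Mellin integral to $\sigma=\frac34$ therefore gives
\[
\sum_kw_ka_\xi(k)k^{-\beta}e^{-k/Y}\ll Q^cVY^{-1/8}=Q^{-1}.
\]
As $w_1=1$ and $w_k=0$ for $1<k\le V$, the terms with $V<k\le Y^2$ have sum $-1+o(1)$. This remains true when $\beta$ is rounded up to a multiple $\beta'$ of $Y^{-3\delta}$. Hence there are $\beta'$ and $N\in[V,Y^2]$ such that
\[
\Bigl|\sum_{N<k\le\min(2N,Y^2)}w_ka_\xi(k)k^{-\beta'}e^{-k/Y}\Bigr|\gg\frac1{\log Q}
\]
for $J'\gg JY^{-3\delta}/\log Q$ of our pairs. Add these inequalities, apply Cauchy--Schwarz in $k$, insert the weight $e^{-k/N}$, and use \eqref{eq:orth}. (This is the Hal\'asz--Montgomery method.) We obtain
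\[
(J'/\log Q)^2\ll N^{-1+3\delta}\bigl(J'N^{1+\delta}+J'^2Q^cN^{3/4}\bigr).
\]
The last term contributes $O(J'^2N^{-1/32})$ and can be absorbed on the left. Thus $J'\ll Y^{10\delta}$ and $J\ll Y^{14\delta}$, which is $O(Q^\varepsilon)$ for small $\delta$.
\end{proof}

A \emph{genus character} of $\OO$ is a primitive Dirichlet character $\psi$ such that $\psi\circ\N\in\XX$. We then say that $\psi\circ\N$ is \emph{of genus type}. The norm group of $\widehat\OO^\times$ contains $(\widehat\Z^\times)^m$, and contains $\Z_p^\times$ for $p\nmid\Delta$. Hence $\psi^m=1$, and $\psi$ is unramified outside $\Delta$. It follows that the conductor of $\psi$ is bounded by a constant times its radical, which divides $\Delta$. It also follows that there are at most $2m^{\omega(\Delta)}$ genus characters.

\begin{proposition}\label{prop:strip}
For every $\varepsilon>0$ there is a $\delta\in(0,\frac1{32}]$ and, for large $Q$, a set $\EE$ of $O(Q^\varepsilon)$ fields with the following property. If $K\notin\EE$ is an $S_m$-field, then in the region $\sigma\ge1-\delta$, $|t|\le Q$:
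\begin{itemize}
\item[{\rm (a)}] $L(s,\chi)\ne0$ for all $\chi\in\XX$ with $\|\chi\|\le Q$ that are not of genus type;
\item[{\rm (b)}] if $m\ge3$ and $\psi$ is a genus character, then $L(s,\psi\circ\N)/L(s,\psi)$ has no zeros or poles.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:linked} with $d=m!$ and $B$ large in terms of $m$. It suffices to show that each $\pi\in\Pi$ accounts for a failure in only $O(1)$ fields.

(a) By Frobenius reciprocity, $\Ind\chi$ has no constituent of dimension $1$. If (a) fails, there is therefore a $\pi\in\Pi$ of dimension at least $2$ in which $W_K$ stabilizes a line. Since $\pi$ is irreducible and $W_K$ is a maximal subgroup of $W_\Q$, the stabilizer of that line is exactly $W_K$. So $W_K$ is the preimage of a closed subgroup of index $m$ in the compact group $G=\overline{\pi(W_\Q)}$. By Lemma~\ref{lem:linked}(a), $G$ has a subgroup of index at most $d!$ that is a closed subgroup of a torus of dimension at most $d$. Hence $G$ has a bounded number of topological generators, and so a bounded number of closed subgroups of index $m$.

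(b) We claim that the standard character of $S_m$ is a rational linear combination of characters $\Ind_{G}^{S_m}\phi$, with $\phi$ of degree $1$, all of whose irreducible constituents are faithful. For $m=3,4$ the standard character is itself of this form. For $m\ge5$, the condition on the constituents says that $\phi\ne1,\sgn|_G$. Let $u$ be a class function orthogonal to all such induced characters. Nilpotent groups are monomial, so the restriction of $u$ to any nilpotent subgroup is a combination of $1$ and $\sgn$. Cyclic subgroups now show that $u$ is constant on the even permutations, and takes the same value on an odd permutation as on its $2$-part. A Sylow $2$-subgroup then shows that $u$ is constant on the odd permutations. So $u$ is orthogonal to the standard character. The latter thus lies in the complex span of our characters, and hence in their rational span.

It follows that a positive power of $L(s,\psi\circ\N)/L(s,\psi)$ is a product of integer powers of functions $L(s,\xi)$, where $\xi=\phi\cdot(\psi\circ\N)$ is a character of $\widetilde K^G$. These pairs are admissible, since $|D_{\widetilde K}|\le Q^{m!}$. If (b) fails, then some $\pi\in\Pi$ is the twist by a character of a faithful irreducible representation of $\operatorname{Gal}(\widetilde K/\Q)$. As $S_m$ has trivial centre, the projective kernel of $\pi$ is $W_{\widetilde K}$. This leaves $O(1)$ choices for $K$.
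\end{proof}

\subsection{Regular orders}

Fix $\varepsilon$, and let $\delta$ and $\EE$ be as in Proposition~\ref{prop:strip}. Put $\LL=(\log Q)^{1/3}$.

\begin{definition}\label{def:regular}
The order $\OO$ is \emph{regular} if
\begin{itemize}
\item[(i)] $K$ is an $S_m$-field not in $\EE$;
\item[(ii)] $\OO$ has at most $\exp(\sqrt\LL)$ genus characters;
\item[(iii)] for every genus character $\psi$, the function $L(s,\psi)$ has no zero in the region
\begin{equation}\label{eq:narrow}
\sigma\ge1-\LL^{-2},\qquad|t|\le e^\LL.
\end{equation}
\end{itemize}
\end{definition}

Condition (iii) always holds for $\psi=1$. If $\OO$ is regular and $\chi$ is of genus type, then $L(s,\chi)$ has no zero in \eqref{eq:narrow}. For $m\ge3$ this follows from Proposition~\ref{prop:strip}(b). For $m=2$ it holds because $L(s,\chi)$ is the product of the $L$-functions of two genus characters.

\begin{lemma}\label{lem:log}
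Let $\LL^{-2}\le w\le\frac14$ and $2\le\tau\le Q$, and let $\chi\in\XX$ with $\|\chi\|\le Q$. Put $Z(s)=L(s,\chi)$ if $\chi\ne1$, and $Z(s)=\frac{s-1}{s+1}\zeta_K(s)$ if $\chi=1$. Suppose that $Z\neq0$ for $\sigma\ge1-w$, $|t|\le\tau$. Then, for $|t|\le\tau-1$ and $\sigma\le2$,
\[
\log Z(s)=o(w\log Q)\quad(\sigma\ge1-\tfrac w2),\qquad Z'(s)/Z(s)\ll\log Q\quad(\sigma\ge1-\tfrac w3).
\]
\end{lemma}

\begin{proof}
Consider discs centred at $1+w+it$, where $|t|\le\tau-\frac12$. For radius $w/2$, the Euler product gives $\log Z\ll\log(1/w)$. For radius $2w$, the convexity bound \cite{Rademacher} gives $\log|Z|\le O(w\log Q)$. By the Borel--Carath\'eodory theorem, $\log Z\ll w\log Q$ for radius $7w/4$. Since $\log(1/w)=o(w\log Q)$, the three circles theorem gives $\log Z=o(w\log Q)$ for radius $3w/2$. The second bound follows from Cauchy's estimate.
\end{proof}

Define the local factors $\Sp=(1-1/p)^{-1}\prod_{\fm\mid p}(1-1/\N\fm)$.

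\begin{lemma}\label{lem:kappa}
If $\OO$ is regular and $\exp((\log Q)^{5/6})\le y\le Q$, then
\[
\kappa^{-1}=(1+o(1))\prod_{p\le y}\Sp\ll\log Q.
\]
\end{lemma}

\begin{proof}
Write $\log(\zeta_K/\zeta)(s)=\sum b_kk^{-s}$. The $b_k$ are bounded and supported on prime powers, and
\[
\sum_k\frac{b_k}ke^{-k/y}=\frac1{2\pi i}\int_{(1)}\log\frac{\zeta_K}{\zeta}(1+z)\,\Gamma(z)y^zdz.
\]
Shift the segment $|\Im z|\le e^\LL/2$ to $\Re z=-\LL^{-2}/2$, using Lemma~\ref{lem:log} for $K$ and for $\Q$. The right side becomes $\log\operatorname{res}_{s=1}\zeta_K(s)+o(1)$. The left side is $\sum_{p\le y}\sum_jb_{p^j}p^{-j}+o(1)$. This proves the formula with $\OO_K$ in place of $\OO$ in the definitions of $\kappa$ and $\Sp$. Passing to $\OO$ changes only the factors with $p\mid\Delta$, and those with $p>y$ contribute $1+o(1)$.
\end{proof}

\subsection{Sums over all characters}

Let $X\le Q^{O(1)}$. Suppose that we are given entire functions $\Phi_\chi$, for $\chi\in\XX$, such that
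\begin{equation}\label{eq:decay}
\Phi_\chi(s)\ll_A(\|\chi\|+|t|)^{-A}\qquad(-1\le\sigma\le2)
\end{equation}
for every $A$. For a family of Dirichlet series $F(s,\chi)$, put
\[
I(F)=\sum_{\chi\in\XX}\frac1{2\pi i}\int_{(2)}\Phi_\chi(s)F(s,\chi)X^sds.
\]
Fix $0<a<b\le\delta/10$. Let $\PP$ be the set of primes $\fp\nmid\Delta$ of degree one with $Q^a<\N\fp\le Q^b$, and put $P(s,\chi)=\sum_{\fp\in\PP}\chi(\fp)\N\fp^{-s}$.

\begin{proposition}\label{prop:sums}
Let $\OO$ be regular.
\begin{itemize}
\item[{\rm (a)}] If $X\ge Q^{2-\delta}$, then $I(-{L^*}'/L^*)=\Phi_1(1)X+O(Xe^{-\LL/4})$.
\item[{\rm (b)}] Let the functions $E(s,\chi)$ be holomorphic for $\sigma>\frac12$, and uniformly bounded on every smaller half-plane. If $X\gg Q^{3/2}$, then $I(PE/L^*)\ll Xe^{-\LL/4}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The difference between ${L^*}'/L^*$ and $L'/L$ is holomorphic and $O(\log Q)$ on $\sigma\ge\frac12$. By the explicit formula, $I(-{L^*}'/L^*)$ is therefore
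\[
\Phi_1(1)X-\sum_\chi\sum_{\beta\ge1/2}\Phi_\chi(\rho)X^\rho,
\]
up to an error $\lesssim\sqrt{XQ}$. A character of genus type has no zero in \eqref{eq:narrow}, so it contributes $O(Xe^{-\LL}\log Q)$. There are at most $\exp(\sqrt\LL)$ of these. For the other characters, \eqref{eq:decay} allows us to restrict to $\|\chi\|,|\gamma|\le T$. By Propositions \ref{prop:density} and \ref{prop:strip}(a), they contribute
\begin{equation}\label{eq:zerosum}
\lesssim X\max_{1/2\le\sigma\le1-\delta}\bigl(Q^{2/(3-2\sigma)}/X\bigr)^{1-\sigma}.
\end{equation}
As $2/(1+2\delta)\le2-2\delta$, this is $\lesssim XQ^{-\delta^2}$, which suffices for small $\eta$.

(b) Suppose first that $\chi$ is of genus type. Move the line of integration to $\sigma=1+1/\log Q$, and then move the segment $|t|\le e^\LL/2$ to $\sigma=1-\LL^{-2}/2$. On the new contour, the Euler factors at $\Delta$ have size $(\log Q)^{O(1)}$. So $1/L^*\ll e^{o(\LL)}$ by Lemma~\ref{lem:log}, while trivially $P\ll e^{b\LL/2}$. Since $X\ge Q$, the characters of genus type contribute $O(Xe^{-\LL/4})$ in total.

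For the other characters we may restrict to $\|\chi\|,|t|\le T$. By \eqref{eq:decay}, horizontal segments are negligible when we shift contours. Lemma~\ref{lem:log} with $w=\delta$, together with Perron's formula, shows that for $x\le U$ the sums of $\mu\chi$ and of $\Lambda\chi$ over ideals prime to $\Delta$ of norm at most $x$ are $\lesssim x^{1-\delta/3}$. Here $\Lambda$ is the von Mangoldt function of $K$. By partial summation,
\[
P(1+\eta+it,\chi)\lesssim Q^{-a\delta/3},\qquad M(\tfrac12+\eta+it,\chi)\lesssim Q^{1/4-\delta/6}.
\]
We now use an identity of the kind introduced by Gallagher \cite{G68}:
\[
1/L^*=R^2/L^*+(2M-L^*M^2).
\]
Integrate the first term on $\sigma=1+\eta$. There $\sum_\chi|R|^2\lesssim1$, by Lemma~\ref{lem:mean} in dyadic ranges, so the contribution is $\lesssim XQ^{-a\delta/3}$. The second term is entire, and we integrate it on $\sigma=\frac12+\eta$, where $P\ll Q^{b/2}$. We bound one factor $M$ pointwise, and treat the rest by Cauchy--Schwarz and Lemma~\ref{lem:second}. The contribution is
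\[
\lesssim X^{1/2}Q^{b/2}Q^{1/4-\delta/6}Q^{1/2}\ll XQ^{-\delta/10}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $X=H^{mn}$ and $Q=C_0H^{m(m-1)}$, with $C_0$ chosen so that $\Delta=|\disc f|\le Q$ whenever $H(f)\le H$. For irreducible $f$, let $\OO=\Z[\theta]=\Z[x]/(f)$. We take $\varepsilon=1/(4m^2)$ in Proposition~\ref{prop:strip}.

We shall use Ekedahl's sieve in the form proved by Poonen \cite[\S5]{Poonen}. If two integer polynomials are coprime over $\Q$, then the points at which their values have a common prime factor exceeding $M$ have upper density tending to $0$ as $M\to\infty$. Here density may be taken over any boxes whose sides all tend to infinity.

\subsection{Almost all polynomials give regular orders}

\begin{lemma}\label{lem:most}
Apart from a proportion $O((\log H)^{-2})$, the polynomials $f$ with $H(f)\le H$ are irreducible and have $\OO$ regular.
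\end{lemma}

\begin{proof}
We check the three conditions of Definition~\ref{def:regular}.

(i) Cover the coefficient box by cubes of side $H$, and apply the large sieve \cite{G73}. A set that omits a fixed positive proportion of the classes modulo $p$, for all but $O(\log H)$ primes $p\le\sqrt H$, then has density $O(H^{-1/2}\log H)$. If $f$ does not have Galois group $S_m$, then some squarefree factorization type never occurs modulo $p$, so this bound applies. It also applies to the $f$ defining a given field $K$. Indeed, for $p\nmid2D_K$, Stickelberger's theorem fixes the parity of the number of irreducible factors of $f$ modulo $p$ whenever that reduction is squarefree. As $|\EE|\ll H^{1/4}$, condition (i) fails with density $O(H^{-1/4}\log H)$.

(ii) As a polynomial in $a_m$, the discriminant has degree $m-1$ and leading coefficient $\pm m^m$. So for squarefree $k\le H$, the density of $f$ with $k\mid\Delta$ is $O(m^{\omega(k)}/k)$. A nonzero $\Delta$ has $O(1)$ prime factors exceeding $H^{1/19}$, and hence the $19$th moment of $\omega(\Delta)$ is $O((\log\log H)^{19})$. Thus $\omega(\Delta)\le\LL^{1/3}$ outside a set of density $O((\log H)^{-2})$, and this inequality implies (ii).

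(iii) Any squarefree $k$ has either a prime factor exceeding $\sqrt H$, or a divisor between $\min(k,\sqrt H)$ and $H$. Varying $a_m$ as above, we see that $k\mid\Delta$ with density $O(\min(k,H)^{-1/3})$. A given character of conductor $q\ll Q$ is therefore a genus character with density $O(q^{-c})$, where $c=1/(3m^2)$.

Now suppose that $L(s,\psi)$ has a zero in \eqref{eq:narrow}. The classical zero-free region and Siegel's theorem give $q\gg_A(\log Q)^A$ for every $A$. By Gallagher's theorem \cite[Theorem 6]{G70}, the primitive Dirichlet $L$-functions of conductor at most $V$ have $O(V^{C(1-\sigma)})$ zeros in total with $\beta\ge\sigma$ and $|\gamma|\le V$. Taking $V=q_0e^\LL$, we find that $O(q_0^{C/\LL^2})$ of our characters $\psi$ have conductor at most $q_0$. Summing $q^{-c}$ over them in dyadic ranges gives $O((\log Q)^{-2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

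\begin{lemma}\label{lem:local}
For random monic $f,g\in\Z_p[x]$ of degrees $m,n\ge2$, the resultant is divisible by $p$ with probability $1/p$, and by $p^2$ with probability $2/p^2-1/p^3$.
\end{lemma}

\begin{proof}
It is well known that two random monic polynomials of positive degrees over $\F_p$ are coprime with probability $1-1/p$. This is the first assertion.

The resultant has valuation $1$ exactly when $(f,g)=(p,x-c)$ for some $c\in\{0,\dots,p-1\}$. For given $c$, with probability $p^{-2}$ we may write $f=(x-c)f_1+pu$ and $g=(x-c)g_1+pv$ with $u,v\in\Z_p$. Then $f_1,g_1,u,v$ are independent and uniformly distributed. We need $f_1$ and $g_1$ to be coprime modulo $p$, and then $f_1(c)v-g_1(c)u$ to be a unit. Each of these successive conditions has probability $1-1/p$. So the valuation is $1$ with probability $p^{-1}(1-1/p)^2$, and the second assertion follows.
\end{proof}

It remains to show that the pairs with $p^2\mid\Res(f,g)$ for some $p>M$ have upper density tending to $0$ as $M\to\infty$. We may assume that $f$ is irreducible. By Ekedahl's sieve, we may also assume that $p\nmid\Delta\cdot\partial\Res/\partial b_n$. Then $0$ is a simple root modulo $p$ of $\N(g(\theta)+z)\in\Z[z]$. So $g(\theta)$ lies in just one prime $\fp$ above $p$, this prime has degree one, and $g(\theta)\in\fp^2$.

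Fix $f$, and write $g=qf+r$ with $r=\sum_{j<m}r_jx^j$. Then $r$ lies in a box $\BB$ given by $|r_j|\le CH^{n-j}$, whose volume has order $Y=H^{mn-m(m-1)/2}$. Each $r$ arises from $O(H^{n(n+1)/2}/Y)$ polynomials $g$. Let $\Lambda_\fp=\{r:r(\theta)\in\fp^2\}$, a lattice of index $p^2$ in $\Z^m$. It suffices to show that these lattices, for $p>M$, together contain $O(Y/M)+o(Y)$ points of $\BB$.

Put $Z=YH^{-m/2}$. A lattice with successive minima $\nu_i$ relative to $\BB$ has $\asymp\prod_i\max(1,u/\nu_i)$ points in $u\BB$. Separating the cases $\nu_m\le1$ and $\nu_m>1$, we get
\[
\#(\Lambda_\fp\cap\BB)\ll Y/p^2+H^{(m-1)/2}\,\#(\Lambda_\fp\cap H^{-1/2}\BB).
\]
The box $H^{-1/2}\BB$ has $O(Z)$ integer points, and each nonzero one lies in $O(\log H)$ of the lattices. So the primes $M<p\le Z$ contribute $O(Y/M+YH^{-1/2}\log H)$.

For $p>Z$ we count ideals instead. There are at most $X^{1+o(1)}/Z$ ideals of $\OO_K$ of norm $O(X)$ that are divisible by some such $\fp^2$. Each has $O((\log H)^m)$ generators whose conjugates are all $O(H^n)$, because a unit cube in logarithmic space contains the images of $O(1)$ units. The contribution is therefore at most $H^{m^2/2+o(1)}$. This is $o(Y)$, since $Y\ge H^{m(m+1)/2}$. \qed

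\subsection{Writing sums over $g$ in terms of Hecke characters}

Put $f_H(x)=H^{-m}f(Hx)$ and $g_H(x)=H^{-n}g(Hx)$, so that $\Res(f,g)=X\Res(f_H,g_H)$. Identify pairs of real monic polynomials with points of $\R^{m+n}$. Let $\Omega$ be the subset of $(-1,1)^{m+n}$ on which $\disc f\cdot\Res(f,g)\ne0$. Fix a smooth function $\varphi$ with compact support in $\Omega$ and $0\le\varphi\le1$, and put $J(f)=\int\varphi(f,g)\,dg$.

Let $f$ be irreducible, with $f_H$ in the projection of the support of $\varphi$. Identify $K_\infty$ with the real polynomials $r$ of degree less than $m$, by $r\mapsto r(\theta/H)$. Define
\[
W(r)=\int\varphi(f_H,qf_H+r)\,dq,
\]
where $q$ runs over the real monic polynomials of degree $n-m$. The roots of $f_H$ are bounded and separated, and $|\N r|\asymp1$ on the support of $W$. Hence $W$ is supported in a fixed compact subset of $K_\infty^\times$, and its derivatives are bounded independently of $f$. Integration by parts shows that $\Phi_\chi(s)=\widehat W(\chi,s)$ satisfies \eqref{eq:decay}. Since $(q,r)\mapsto qf_H+r$ has Jacobian $1$, we also have
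\begin{equation}\label{eq:mass}
\Phi_1(1)=|\disc f_H|^{1/2}J(f_H).
\end{equation}

\begin{lemma}\label{lem:division}
Let $c$ be a function on the invertible integral ideals of $\OO$ with $c(\fa)\ll\log(2\N\fa)$, and put $F(s,\chi)=\sum_\fa c(\fa)\chi(\fa)\N\fa^{-s}$. Then
\[
\sum_g\varphi(f_H,g_H)\,c(g(\theta)\OO)=\frac{H^{n(n+1)/2}}{\kappa\,|\disc f_H|^{1/2}}\cdot\frac{I(F)}X+O(1).
\]
\end{lemma}

\begin{proof}
Write $g=qf+r$ and $\alpha=r(\theta)=g(\theta)$. This is a bijection between the polynomials $g$ and the pairs consisting of a monic $q\in\Z[x]$ of degree $n-m$ and an element $\alpha\in\OO$. By Poisson summation, the sum of $\varphi(f_H,g_H)$ over $q$ is
\[
H^{(n-m)(n-m+1)/2}\,W(\alpha X^{-1/m})+O_A(H^{-A}).
\]
The sum and the main term both vanish for all but $H^{O(1)}$ values of $\alpha$. Now group the $\alpha$ according to the ideal they generate, apply Lemma~\ref{lem:poisson}, and use $\Delta=H^{m(m-1)}|\disc f_H|$.
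\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b)}

The hypothesis $n\ge2(m-1)$ says that $X\gg Q^2$. Let $\OO$ be regular, and take $c$ to be the von Mangoldt function restricted to ideals prime to $\Delta$. Then $F=-{L^*}'/L^*$. On the support of $\varphi$ we have $|\Res(f,g)|\asymp X$, so a prime resultant cannot divide $\Delta$. There are $O(X^{1/2})$ prime power ideals whose norm is $O(X)$ and not prime. Each has $O(1)$ generators $\alpha$ in the relevant range, so their contribution is $O(H^{n(n+1)/2}(Q/X)^{1/2}\log X)$.

Put $y=\exp((\log Q)^{5/6})$. Lemmas \ref{lem:division} and \ref{lem:kappa}, Proposition~\ref{prop:sums}(a) and \eqref{eq:mass} now give
\begin{equation}\label{eq:perf}
\sum_{g:\ |\Res|\text{ prime}}\varphi(f_H,g_H)\log|\Res(f,g)|=H^{n(n+1)/2}\Bigl((1+o(1))J(f_H)\prod_{p\le y}\Sp+o(1)\Bigr).
\end{equation}
For any $f$, both the left side and the main term are $O(H^{n(n+1)/2}\log H)$. By Lemma~\ref{lem:most}, the exceptional $f$ are therefore negligible when we sum.

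The quantity $(1-1/p)\Sp$ is the probability, for given $f$ and random $g$, that $p\nmid\Res(f,g)$. So $u_p(f)=\Sp-1$ depends only on $f$ modulo $p$, satisfies $|u_p|\le C/p$, and has mean zero by Lemma~\ref{lem:local}. Expand $\prod_{p\le y}\Sp=\sum_du_d(f)$, where $u_d=\prod_{p\mid d}u_p$ and $d$ runs over the squarefree integers with no prime factor exceeding $y$. For $d\le\sqrt H$, splitting into residue classes modulo $d$ gives
\[
\sum_fJ(f_H)u_d(f)=H^{m(m+1)/2}\Bigl(1_{d=1}\int\varphi+O(C^{\omega(d)}/H)\Bigr).
\]
For the remaining $d$, Rankin's trick gives
\[
\sum_{d>\sqrt H}|u_d(f)|\le H^{-1/(2\log y)}\prod_{p\le y}(1+Ce/p)=o(1).
\]
Summing \eqref{eq:perf} over $f$, and using $\log|\Res|=\log X+O(1)$, we obtain
\begin{equation}\label{eq:smooth}
\sum_{|\Res(f,g)|\text{ prime}}\varphi(f_H,g_H)=\Bigl(2^{-m-n}\int\varphi+o(1)\Bigr)\frac{|\FF(H)|}{\log X}.
\end{equation}

Finally, we remove the weight. Consider the pairs with $(f_H,g_H)$ in a fixed box $B\subset\R^{m+n}$. For squarefree $d\le H$, a proportion $1/d+O_B(1/H)$ of them have $d\mid\Res(f,g)$. A proportion $O_B(1/H)$ have $|\Res(f,g)|\le H$, as one sees by varying $b_n$. By Selberg's sieve, for large $H$ at most $C\operatorname{vol}(B)|\FF(H)|/\log H$ of them have prime resultant, with $C$ independent of $B$. We can choose $\varphi$ to equal $1$ on $[-1,1]^{m+n}$ outside finitely many boxes of arbitrarily small total volume. Part (b) now follows from \eqref{eq:smooth}. \qed

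\subsection{Proof of Theorem~\ref{thm:main}(c)}

The hypothesis now says that $X\gg Q^{3/2}$. Fix $M_0$. For given $f$, let $\iota(k)$ be $1$ if the largest divisor of $k$ composed of primes dividing $\Delta$ is at most $M_0$, and $0$ otherwise. The pairs with $\iota(\Res(f,g))=0$ have upper density tending to $0$ as $M_0\to\infty$. Indeed, Ekedahl's sieve deals with large common prime factors of $\Delta$ and the resultant, and for each fixed $p$ the density of pairs with $p^j\mid\Res(f,g)$ tends to $0$ as $j\to\infty$.

Let $\OO$ be regular. Take $b=\min(\delta/10,1/(4m^2))$ and $0<a<b/3$. Let $\omega_\PP(\fa)$ be the number of $\fp\in\PP$ dividing $\fa$, and put $c(\fa)=\iota(\N\fa)\lambda(\N\fa)\omega_\PP(\fa)$. By complete multiplicativity,
\[
F(s,\chi)=-P(s,\chi)\sum_\fd\frac{\lambda(\N\fd)\chi(\fd)}{\N\fd^s}\prod_{\fp\nmid\Delta}\Bigl(1-\frac{\lambda(\N\fp)\chi(\fp)}{\N\fp^s}\Bigr)^{-1}.
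\]
Here $\fd$ runs over the invertible integral ideals of norm at most $M_0$ supported on the primes dividing $\Delta$. There are $O_{M_0}(1)$ of these, since they are sublattices of bounded index in $\Z^m$. As $\lambda(\N\fp)=-1$ for primes of degree one, we have $F=PE/L^*$ with $E$ as in Proposition~\ref{prop:sums}(b). That proposition, with Lemmas \ref{lem:division} and \ref{lem:kappa}, gives
\begin{equation}\label{eq:weighted}
\sum_g\varphi(f_H,g_H)\,\iota(\Res)\lambda(\Res)\,\omega_\PP(g(\theta)\OO)=o(H^{n(n+1)/2}).
\end{equation}

Put $\ell=\sum_{\fp\in\PP}1/\N\fp$. Comparing Lemma~\ref{lem:kappa} for $y=Q^a$ and $y=Q^b$ shows that $\ell=\log(b/a)+o(1)$. If $\N\fa\le Q^{2b}$, then $\N\fa\le\sqrt H$, and a proportion $\N\fa^{-1}(1+O(H^{-1/2}))$ of the $g$ have $g(\theta)\in\fa$. So $\omega_\PP(g(\theta)\OO)-\ell$ has mean square $O(\ell)$. By Cauchy--Schwarz and \eqref{eq:weighted},
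\[
\sum_g\varphi(f_H,g_H)\,\iota(\Res)\lambda(\Res)\ll\bigl((\log(b/a))^{-1/2}+o(1)\bigr)H^{n(n+1)/2},
\]
with implied constant depending only on $m$ and $n$. Sum over $f$ using Lemma~\ref{lem:most}, and let $H\to\infty$. Then let $a\to0$, let $M_0\to\infty$, and let $\varphi$ increase to $1_\Omega$. This proves (c). \qed

\begin{remark}\label{rem:grh}
Assume the Riemann hypothesis for Hecke $L$-functions. In Proposition~\ref{prop:sums}, we may then move the integral to $\sigma=\frac12+\eta$ for each $\chi$ not of genus type, and on that line $1/L^*$ and ${L^*}'/L^*$ are $\lesssim1$. These characters contribute $\lesssim X^{1/2}Q^{(1+b)/2}$. For all $n\ge m$ we have $X\gg QH^m$, so this saves a power of $H$ with our choice of $b$. The rest of the argument is unchanged, and Conjecture~\ref{conj} follows.
\end{remark}

\section{Primes in ideal classes}\label{sec:classes}

We now prove Theorem~\ref{thm:classes}. Take $\OO=\OO_K$, and let $Q$ be the power of $2$ with $Q/2<|D_K|\le Q$. Fix a smooth function $u$ with compact support in $(0,\infty)$, and let $\widetilde u$ be its Mellin transform. Put $\Phi_\chi=\overline{\chi(C)}\,\widetilde u$ if $\chi$ is a character of the class group, and $\Phi_\chi=0$ otherwise. Then
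\[
I(-{L^*}'/L^*)=h_K\sumstar_{\fa\in C}\Lambda(\fa)\,u(\N\fa/X).
\]
Since $h_K\ll Q^{1/2+\varepsilon}$ and $A>1$, proper prime powers and primes dividing $D_K$ contribute $o(X)$. By approximating $1_{(1/2,1]}$ from above and below, it suffices to show that the left side is $\widetilde u(1)X+o(X)$.

In case (a), the discriminant is squarefree, so every nontrivial inertia group is generated by a transposition. The inertia groups generate the Galois group, which is transitive and hence equals $S_m$. As $m\ge3$, every $p$ also lies under an unramified prime of $K$. The norm is therefore surjective on local units, and the only genus character is the trivial one. So $\OO_K$ is regular unless $K\in\EE$, and Proposition~\ref{prop:sums}(a) applies. The exceptional set is obtained by taking, for each power of two $Q$, the members of $\EE$ with $Q/2<|D_K|\le Q$.

In case (b), we use the explicit formula as in the proof of Proposition~\ref{prop:sums}(a). Proposition~\ref{prop:density} holds for every $K$, so \eqref{eq:zerosum}, with the given $\delta$, bounds the contribution of the zeros of all the class group $L$-functions. This bound saves a power of $Q$ when $A>2/(1+2\delta)$. \qed

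\end{document}
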